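\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\dvol}{\,d\mathrm{vol}}
\newcommand{\MinA}{\operatorname{MinA}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title{Cutting Three Dimensional Manifolds with Scalar Curvature Bounded Below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Laplace eigenvalues of a closed three dimensional manifold satisfy $\lambda_k\vol^{2/3}\le C(k\beta)^{2/3}$, where $C$ is an absolute constant and $\beta=1+b_1+\int\Scal_-^{3/2}$. If the manifold is oriented, it also contains a closed embedded minimal surface of area at most $C\beta^{1/3}\vol^{2/3}$. So these two estimates, known under a lower Ricci curvature bound, need only a lower scalar curvature bound once the first Betti number is controlled. Both follow from a conformally invariant theorem: every absolutely continuous measure can be cut into two comparable parts by a function of $3$-energy at most $C\beta$. Spheres glued by tunnels show that the dependence of the first eigenvalue on $b_1$ is optimal.
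\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the quantities that a lower bound on scalar curvature controls on a closed three dimensional manifold, $M^3$. Gromov has asked for a compactness theory for such manifolds, parallel to the one for Ricci curvature \cite{Gromov}. Any such theory needs a priori estimates, and among those of the Ricci theory are two which involve no distances, only the volume. If $\Ric\ge0$ then
\be\label{ricci}
\lambda_k(M^3)\le C\left(\frac{k}{\vol(M^3)}\right)^{2/3}\quad\textrm{ and }\quad \MinA(M^3)\le C\vol(M^3)^{2/3}.
\ee
Here $0=\lambda_0<\lambda_1\le\cdots$ are the eigenvalues of the Laplacian and $\MinA$ is the infimum of the areas of closed minimal surfaces. The first estimate is due to Buser and Li-Yau \cite{Buser}\cite{LY}. The second is due to Glynn-Adey--Liokumovich and Sabourau \cite{GL}\cite{Sabourau}, who bound the min-max width. Some curvature hypothesis is needed. Colbois and Dodziuk showed that every closed three manifold has metrics of unit volume with $\lambda_1$ arbitrarily large \cite{CD}, and the width of a unit volume three sphere is also unbounded \cite{PS}\cite{AM}.

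Basilio, Dodziuk and Sormani showed how much can be lost when $\Ric\ge0$ is weakened to $\Scal>0$ \cite{BDS}. By sewing a manifold with many small tunnels they pull a curve to a point, and the limit space fails the test for nonnegative scalar curvature by volumes of balls. They proposed to exclude this by assuming lower bounds on both $\vol$ and $\MinA$. Kazaras and Xu later pulled strings with almost nonnegative scalar curvature and no change of topology \cite{KX}. These examples suggest that distances are the wrong thing to estimate. They leave open whether estimates like (\ref{ricci}) survive.

Here we prove that they do, and that handles are the only obstruction. Let $\Scal_-=\max\{-\Scal,0\}$ and let
\be\label{beta}
\beta=\beta(M,g)=1+b_1(M)+\int_M\Scal_-^{3/2}\dvol.
\ee
For every closed connected Riemannian three manifold we prove [Theorem~\ref{thm-eigen}]
\be\label{intro-eigen}
\lambda_k(M,g)\le C\left(\frac{k\,\beta}{\vol(M,g)}\right)^{2/3}\qquad\forall k\ge1,
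\ee
and when $M$ is oriented we prove [Theorem~\ref{thm-width}]
\be\label{intro-width}
\MinA(M,g)\le C\beta^{1/3}\vol(M,g)^{2/3}.
\ee
The constant $C$ is absolute. In both estimates $\beta$ may be computed with any metric conformal to $g$. In particular (\ref{ricci}) holds, with one constant, for every metric on $\mathbb S^3$ that is conformal to a metric with $\Scal\ge0$.

Thus a sequence with $\Scal\ge-\kappa$, bounded $b_1$ and $\vol\ge V_0>0$ has each $\lambda_k$ uniformly bounded. For oriented manifolds with $\Scal\ge-\kappa$ and bounded $b_1$, the lower bound on volume proposed in \cite{BDS} is a consequence of the lower bound on $\MinA$. The power of $k$ in (\ref{intro-eigen}) is optimal by Weyl's law. The power of $b_1$ is optimal for $k=1$ [Example~\ref{ex-expander}], and the curvature term cannot be removed by \cite{CD}.

Both estimates come from one cutting theorem [Theorem~\ref{thm-cut}]. For every absolutely continuous probability measure $\mu$ on $M$ there is a function $f:M\to[0,1]$ with
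\be\label{intro-cut}
\mu\{f=0\}\ge\frac1C,\qquad \mu\{f=1\}\ge\frac1C,\qquad \int_M|\nabla f|^3\dvol\le C\beta.
\ee

On surfaces, the analogues of (\ref{intro-eigen}) are the theorems of Hersch, Yang-Yau and Korevaar \cite{Hersch}\cite{YY}\cite{Korevaar}, with the genus in place of $\beta$. They rest on conformal maps to the sphere. In higher dimensions Korevaar bounds the eigenvalues in a conformal class by a constant that depends on the Ricci curvature of a reference metric; see also \cite{GNY}\cite{Hassannezhad}. Those proofs use covering properties of metric balls, which scalar curvature does not provide. Under scalar curvature bounds, Munteanu and Wang estimated the bottom of the spectrum of noncompact three manifolds \cite{MW2}. Marques-Neves and Liokumovich-Maximo bounded widths and waists in terms of a positive lower bound on $\Scal$ \cite{MN}\cite{LM}. We know of no earlier bound for $\lambda_1\vol^{2/3}$ or $\MinA/\vol^{2/3}$, even among metrics of positive scalar curvature on $\mathbb S^3$.

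We prove (\ref{intro-cut}) by contradiction. If $\mu$ cannot be cut, then every function of moderate energy is nearly constant with respect to $\mu$, so $\mu$ acts as a perfect conductor. We drive a current from one connected source, through this conductor, into $N$ sinks of size $s$. Scalar curvature prevents the density of the current from changing quickly from one level set to the next. It follows that the source is surrounded by a region of size much larger than $s$. We use $N$ such regions as new sinks and repeat. The sizes grow without bound, which is impossible in a compact manifold.

Curvature enters only through Lemma~\ref{lem-level}, which is proven in the Appendix. That lemma uses Stern's method of applying the Gauss-Bonnet theorem to level sets \cite{Stern}, and it is modelled on the monotonicity formulas for harmonic and $p$-harmonic functions in \cite{MW1}\cite{AMMO}. We apply the method to an equation that behaves like Laplace's equation for small gradients and like the $4$-Laplace equation for large ones.

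We do not prove a compactness theorem, and our constant is far from sharp. The case of surfaces \cite{Hassannezhad} suggests the following improvement, which we have not proven.

\begin{conj}
One may replace $k\beta$ by $k+\beta$ in (\ref{intro-eigen}).
\end{conj}

\section{Background}\label{S:background}

We first recall what we need about conformal changes and min-max theory. We then introduce the potentials used in the proof and state our lemma on their level sets. Throughout, $M$ is a closed connected three manifold. The letters $C$ and $c$ denote positive absolute constants.

\subsection{Review of conformal invariants}

In dimension three the integral $\int|\nabla f|^3\dvol$ does not change under a conformal change of metric. Let $Y$ be the Yamabe constant of the conformal class $[g]$. If $Y\ge0$ the class contains a metric with $\Scal\ge0$. If $Y<0$ it contains a metric of unit volume with $\Scal=Y$, and this metric minimizes $\int\Scal_-^{3/2}$ in the class (cf. \cite{LP}). So
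\be\label{beta-conf}
\beta[g]:=\min_{g'\in[g]}\beta(M,g')=1+b_1(M)+\max\{-Y,0\}^{3/2}.
\ee

\subsection{Review of min-max theory}

The following is the Almgren-Pitts theorem \cite{Pitts}. Zhou's discretization theorem \cite[Section 5]{Zhou} allows one to apply it to families that are continuous only in $L^1$.

\begin{thm}[\cite{Pitts}\cite{Zhou}]\label{thm-minmax}
Suppose $M$ is oriented and $\Omega_t$, $t\in[0,1]$, is an $L^1$ continuous family of sets of perimeter at most $W$, with $\Omega_0=\emptyset$ and $\Omega_1=M$. Then $M$ contains a smooth closed embedded minimal surface of area at most $W$.
\end{thm}

\subsection{Potentials and their level sets}\label{sect-potential}

Fix $g$ and let $\beta$ be as in (\ref{beta}). Note that $\beta$ does not change when $g$ is rescaled. We normalize volume and area by
\[
dV=\beta^{-1}d\mathrm{vol},\qquad dS=\beta^{-1}d\mathrm{Area},
\]
and $\|\cdot\|_q$ is the norm of $L^q(dV)$. Let
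\[
D_2(f)=\tfrac12\|\nabla f\|_2^2,\qquad D_4(f)=\tfrac14\|\nabla f\|_4^4,\qquad E=D_2+D_4,\qquad A(\xi)=(1+|\xi|^2)\xi.
\]
All our functions lie in $W^{1,4}(M)$. They are therefore H\"older continuous, and we may prescribe their values on any compact set. The energy is uniformly convex: if $f$ minimizes $E$ in a convex class of functions containing $f'$, then
\be\label{convex}
E(f')-E(f)\ge c\,E(f'-f).
\ee

Let $P$ and $Q$ be disjoint nonempty compact sets with $P$ connected, and let $\tau>-1$. The \emph{potential} of $(P,\tau,Q)$ is the minimizer $u$ of $E$ with $u=\tau$ on $P$ and $u=-1$ on $Q$. We call $P$ the source and $Q$ the sink. We have $-1\le u\le\tau$. Away from $P\cup Q$ the function $u$ is smooth and solves $\dv A(\nabla u)=0$, and it is smooth up to any smooth part of the boundary \cite{Lieberman}.

Let $t\in(-1,\tau)$. By the maximum principle, each component of $\{u>t\}$ meets $P$ and each component of $\{u<t\}$ meets $Q$. So $\{u>t\}$ is connected. So is $\{u\ge t\}$, being a nested intersection of compact connected sets.

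Write $\varrho=|\nabla u|$. The \emph{flux}
\[
\Phi=\int_{u=t}(\varrho+\varrho^3)\,dS
\]
is the same for all regular values $t\in(-1,\tau)$. By the coarea formula,
\be\label{coarea}
\int_{u\in I}(\varrho^2+\varrho^4)\,dV=\Phi|I|\qquad\textrm{for every interval }I\subset[-1,\tau].
\ee
We measure the part of the flux that passes at small gradient by
\[
Z(t)=\int_{u=t}\Xi(\varrho)(\varrho+\varrho^3)\,dS,\qquad\textrm{where}\qquad\Xi(\varrho)=\int_\varrho^\infty\frac{1+3r^2}{(1+r^2)^2}\,dr.
\]
The function $\Xi$ decreases from $\Xi(0)=\pi$ to $0$, with $|\Xi'|\le2$ and $\Xi(\varrho)\le C/(1+\varrho)$. So $0\le Z\le\pi\Phi$. We also let
\[
h(t)=\int_{u=t}\frac{|\nabla\varrho|^2}{\varrho^2}\,dS.
\]

\begin{lem}\label{lem-level}
There is a function $p\ge0$ such that
\be\label{level}
Z''+\tfrac34h\le p
\ee
as distributions on $(-1,\tau)$. If $\{u<t\}$ has at most $n$ components for every $t$ in an interval $I$, then
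\be\label{p-bound}
\int_Ip\,dt\le4\pi n|I|+(\Phi|I|)^{1/3}.
\ee
If $P$ is a small closed geodesic ball of radius $r$, then $Z$ is $C^1$ up to $t=\tau$ and
\be\label{top}
|Z(\tau)|+|Z'(\tau)|\le C(M,g)(1+\Phi)\,r^{1/3}.
\ee
\end{lem}

By (\ref{level}), $Z$ agrees almost everywhere with a locally Lipschitz function. We always use that representative.

\section{Measures that Cannot be Cut}\label{S:concentrated}

In this section we study a measure for which (\ref{intro-cut}) fails. We define capacities relative to such a measure and show that sets of bounded capacity can be kept apart at almost no cost in energy.

\begin{defn}
A probability measure $\mu$, absolutely continuous with respect to volume, is $K$-concentrated if every $f\in W^{1,4}$ with $0\le f\le1$ and $\|\nabla f\|_3^3\le K$ satisfies
\[
\min\big\{\mu\{f=0\},\,\mu\{f=1\}\big\}<1/K.
\]
\end{defn}

This condition does not change when $g$ is rescaled. Until the end of Section~\ref{S:scales}, $\mu$ is $K$-concentrated. We will take $K$ large depending on various constants, but never on $M$, $g$ or $\mu$.

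\subsection{Functions of bounded energy}

\begin{lem}\label{lem-var}
Given $B$, the following hold for $K$ sufficiently large. Suppose $|f|\le B$ and $E(f)\le B$, and let $\bar f=\int f\,d\mu$. Then
\be\label{var}
\int(f-\bar f)^2\,d\mu\le2K^{-1/3}.
\ee
If in addition $\mu\{f\le1/2\}\ge9/10$, then some component of $\{f<1\}$ has measure at least $1/2$.
\end{lem}

\begin{proof}
We have $\|\nabla f\|_3^3\le\|\nabla f\|_2\|\nabla f\|_4^2\le3B$. Let $m$ be a median of $f$ and let $a=K^{-1/6}$. The functions $\min\{(f-m)^\pm/a,1\}$ have $3$-energy at most $3BK^{1/2}\le K$, and each vanishes on a set of measure at least $1/2$. So $\mu\{|f-m|\ge a\}<2/K$, which gives (\ref{var}).

Now suppose every component of $\{f<1\}$ has measure less than $1/2$. Then there is a union of components, $\Omega$, with $1/5\le\mu(\Omega\cap\{f\le1/2\})\le1/2$. Consider the function equal to $\min\{2(1-f),1\}$ on $\Omega$ and to $0$ elsewhere. It has bounded energy and takes each of the values $0$ and $1$ on a set of measure at least $1/5$. This is impossible for large $K$.
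\end{proof}

\subsection{Capacity relative to a measure}

Let $\theta_0\in(0,1)$ be an absolute constant, to be fixed in Section~\ref{S:scales}. Let $\Lambda_0=K^{1/6}$ and let $\Lambda$ be any number in $[\Lambda_0,\theta_0^{-1/2}\Lambda_0]$. Then $\Lambda$ is large, while $\Lambda$ times the left side of (\ref{var}) is small. For a compact set $P$ and $\tau\ge0$ define
\[
J(f)=E(f)+\frac\Lambda2\int f^2\,d\mu,\qquad \Capa(P,\tau)=\min\{J(f):\ f=\tau\textrm{ on }P\},
\]
and let $\Capa(P)=\Capa(P,1)$. The minimizer is unique and takes values in $[0,\tau]$. For $\tau=1$ we call it $f_P$. Inequality (\ref{convex}) holds with $J$ on the left in place of $E$. Taking maxima of functions shows that capacity is subadditive. We also have $\Capa(P,\tau/2)\le\Capa(P,\tau)/4$.

\subsection{Keeping two sets apart}

\begin{lem}\label{lem-sep}
Given $B\ge1$ and $\epsilon>0$, the following holds for $K$ sufficiently large. For every compact set $H$ with $\Capa(H)\le B$ there is a connected open set $U\subset M\setminus H$, with $\mu(U)\ge1/2$, which has this property. If $P\subset U$ is compact, $0\le\tau\le B$ and $\Capa(P,\tau)\le B$, then there is a function $f'$ with
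\[
f'=\tau\textrm{ on }P,\qquad f'=0\textrm{ on }H,\qquad E(f')\le\Capa(P,\tau)+\epsilon.
\]
\end{lem}

\begin{proof}
Let $H_1=H$, $f_i=f_{H_i}$ and $H_{i+1}=\{f_i\ge1/2\}$ for $i=1,\ldots,m$, where $m$ will depend only on $B$ and $\epsilon$. The test function $\min\{2f_i,1\}$ shows that $\Capa(H_{i+1})\le16\Capa(H_i)$. So $\int f_m^2\,d\mu\le16^mB/\Lambda$. By Lemma~\ref{lem-var} applied to $2f_m$, some component $U$ of $M\setminus H_{m+1}$ has $\mu(U)\ge1/2$.

Given $\chi$ with $0\le\chi\le1$, we test the Euler-Lagrange equation of $f_i$ with $\chi^4(1-f_i)$, which vanishes on $H_i$:
\[
\int\chi^4A(\nabla f_i)\cdot\nabla f_i\,dV=4\int\chi^3(1-f_i)A(\nabla f_i)\cdot\nabla\chi\,dV+\Lambda\int\chi^4f_i(1-f_i)\,d\mu.
\]
By Young's inequality the left side is at most $CJ(\chi)$. Let $\psi_i=(2f_i-1)^+$ and $\psi=\frac1m\sum_i\psi_i$. The gradients of the $\psi_i$ vanish almost everywhere outside the disjoint sets $H_{i+1}\setminus H_i$. Thus
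\be\label{flat}
\int_{\chi=1}\big(|\nabla\psi|^2+|\nabla\psi|^4\big)\,dV\le\frac Cm\,J(\chi).
\ee
Both $\psi$ and $\psi_1$ equal $1$ on $H$ and $0$ on $U$, and $E(\psi_1)\le16B$.

Let $f$ be the minimizer for $\Capa(P,\tau)$. For $a\in(0,1)$ let
\[
f'=(f-a)^+(1-\psi)+\min\{\tau,a\}(1-\psi_1).
\]
This function has the required values on $P$ and $H$. Its gradient is the sum of three terms. The first, $(1-\psi)\nabla(f-a)^+$, has norm at most $|\nabla f|$. The second, $-(f-a)^+\nabla\psi$, has energy at most $CB^5a^{-4}/m$, by (\ref{flat}) with $\chi=\min\{f/a,1\}$. The third has energy at most $16a^2B$. We choose $a$ small and then $m$ large, and apply the triangle inequality in $L^2$ and $L^4$.
\end{proof}

\section{Driving a Current from One Source into Many Sinks}\label{S:current}

We now take $N$ sinks whose flux passes mostly at small gradient and connect them to a single source. A definite part of the flux then passes at small gradient over a long range of levels, of length comparable to $\sqrt\Phi$.

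\begin{prop}\label{prop-current}
There are absolute constants $\eta,c_1,c_2\in(0,1)$ and $N_0$, independent of $\theta_0$ and with $4c_2\le c_1$, such that given $N\ge N_0$, $B\ge1$ and $\epsilon>0$ the following holds for $K$ sufficiently large.

Let $Q$ be a union of compact connected sets $Q_1,\ldots,Q_N$, let $\Phi_0=\Capa(Q)$, and suppose
\be\label{sink-hyp}
N/\eta\le\Phi_0\le B,\qquad D_4(f_Q)\le\eta\,\Phi_0,\qquad \Capa(Q_i)\ge1/B\quad\forall i.
\ee
Let $H_*$ be a compact set with $\Capa(H_*)\le B$, and let $T=c_1\sqrt{\Phi_0}$. Then there is a compact connected set $P$, disjoint from $Q$, such that the potential $u$ of $(P,T,Q)$ has flux $\Phi\in[\Phi_0,3\Phi_0]$ and satisfies
\be\label{near-min}
J(u^+)\le\Capa(P,T)+\epsilon,\qquad\Lambda\int u^2\,d\mu\le\epsilon,\qquad\int_{H_*\cap\{u>0\}}(\varrho^2+\varrho^4)\,dV\le\epsilon.
\ee
Furthermore,
\be\label{Z-long}
Z\ge2\Phi\ \textrm{ on }\big[1,2c_2\sqrt{\Phi_0}\big]\qquad\textrm{and}\qquad\int_2^{T/2}t\,h(t)\,dt\le C\Phi.
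\ee
\end{prop}

\begin{proof}
Let $\delta>0$ be small. We write $o(1)$ for a quantity that can be made as small as we like by choosing $\delta$ small and then $K$ large, depending only on $N$, $B$ and $\theta_0$. We will choose $c_1$ first, then $c_2$ and $\eta$, and then $N_0$. We assume $T>4$.

\medskip\noindent\textbf{Step 1: Competitors.}
Let
\[
B_1=4(1+T)^4\Phi_0,\qquad \tilde f=\frac{(f_Q-\delta)^+}{1-\delta},\qquad H=H_*\cup\{f_Q\ge\delta\}.
\]
Then $J(\tilde f)\le\Phi_0+o(1)$ and $\Capa(H)\le2\delta^{-4}B$. Let $U$ be given by Lemma~\ref{lem-sep} for this $H$, with error $\delta$ and with a bound exceeding $B_1$, $T$ and $2\delta^{-4}B$.

Suppose $P\subset U$ is compact and connected, $0\le\tau\le T$ and $\Capa(P,\tau)\le B_1$. Let $u$ be the potential of $(P,\tau,Q)$. For $m\in[0,\tau]$, let $f'$ be the function given by Lemma~\ref{lem-sep} for $(P,\tau-m)$, and let
\[
u_m=m+f'-(1+m)\tilde f.
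\]
This equals $\tau$ on $P$ and $-1$ on $Q$. Since $f'=0$ on $H$ and $\tilde f=0$ outside $H$, their energies add:
\be\label{upper}
E(u)\le E(u_m)\le\Capa(P,\tau-m)+(1+m)^4\Phi_0+o(1).
\ee
In particular $E(u)$ is bounded, so Lemma~\ref{lem-var} gives
\be\label{var-u}
\Lambda\int(u-\bar u)^2\,d\mu=o(1).
\ee

\medskip\noindent\textbf{Step 2: Choosing the source.}
Fix a closed geodesic ball in $U$. Its radius is taken so small, depending on $(M,g)$, that the right side of (\ref{top}) is less than $1/(T+1)$ whenever $\Phi\le3\Phi_0$. Choose a compact connected smooth domain $U'\subset U$ containing this ball, with $\mu(U')\ge2/5$.

We follow a path of pairs $(P,\tau)$. First $P$ is the ball and $\tau$ rises from $0$ to $T$. Then $\tau=T$ and $P$ grows to $U'$ through the closed neighborhoods of the ball in the path metric of $U'$. Along this path $\Capa(P,\tau)$ is continuous and $u$ varies continuously in $C^0$. Indeed, $W^{1,4}\subset C^0$ is compact and minimizers are unique, and a competitor for one pair becomes a competitor for nearby pairs after a small dilation and a truncation.

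The capacity starts at $0$, and $\Capa(U',T)\ge\Lambda T^2/5>B_1$. We stop the path when the capacity first equals $B_1$. At the start $\bar u\le0$. At the end $\bar u\ge0$. Otherwise we use $\min\{(u-\bar u)^+,\tau\}$ as a competitor for $\Capa(P,\tau)$, and (\ref{var-u}) and (\ref{upper}) with $m=\tau/2$ give
\[
B_1\le E(u)+o(1)\le\tfrac14B_1+(1+T)^4\Phi_0+o(1)=\tfrac12B_1+o(1).
\]
So we may fix a pair $(P,\tau)$ on the path with $\bar u=0$. We will see in Step 5 that $\tau=T$.

\medskip\noindent\textbf{Step 3: The two sides of the potential.}
We have $u^+=\tau$ on $P$ and $u^-=1$ on $Q$, where $u=u^+-u^-$. So (\ref{var-u}) gives
\[
E(u^+)\ge\Capa(P,\tau)-o(1),\qquad E(u^-)\ge\Phi_0-o(1).
\]
Compare this with (\ref{upper}) for $m=0$. We find that $u^+$ and $u^-$ minimize $J$ for their boundary values up to an error $o(1)$, and that $E(u_0)\le E(u)+o(1)$. By uniform convexity,
\[
E(u^--f_Q)+E(\tilde f-f_Q)+E(u-u_0)=o(1).
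\]
Since $u_0=f'-\tilde f$, we get $E(u^+-f')=o(1)$. As $f'=0$ on $H_*$, all of (\ref{near-min}) holds, with $\tau$ in place of $T$.

By (\ref{coarea}), $\Phi=2D_2(u^-)+4D_4(u^-)$. Here $E(u^-)=\Phi_0+o(1)$ and $D_4(u^-)\le\eta\Phi_0+o(1)$, so $\Phi_0\le\Phi\le3\Phi_0$. Since $\pi-\Xi(\varrho)\le\min\{2\varrho,\pi\}$,
\[
\int_{-1}^0(\pi\Phi-Z)\,dt\le2\|\nabla u^-\|_3^3+\pi\|\nabla u^-\|_4^4\le C\sqrt\eta\,\Phi.
\]
So for $\eta$ small there is $t_0\in(-1,0)$ with
\be\label{Z-t0}
Z(t_0)\ge3\Phi.
\ee

\medskip\noindent\textbf{Step 4: Counting components.}
Each set $\{u<t\}$ has at most $N$ components, because each component contains some $Q_i$. We claim that $\{u<t\}$ is connected for $1\le t<\tau$. It suffices to prove this for $t=1$.

By Lemma~\ref{lem-var}, one component of $\{u<1\}$ has measure at least $1/2$. Let $\Omega$ be the union of the others. The function equal to $\min\{1-u,1/2\}$ on $\Omega$ and to $0$ elsewhere has bounded energy and vanishes on a set of measure at least $1/2$. Applying (\ref{var}) to this function and to $u$ gives $\mu(\Omega)\le CK^{-1/3}$. So $\Lambda\mu(\Omega)=o(1)$.

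Replace $u^+$ by $1$ on $\Omega$. The result is a competitor for $\Capa(P,\tau)$. Since $u^+$ is minimizing up to $o(1)$, the energy of $u$ in $\Omega\cap\{0<u<1\}$ is $o(1)$. The flux through $\Omega\cap\{u=t\}$ does not depend on $t\in(-1,1)$, so the energy of $u$ in $\Omega\cap\{u<0\}$ is also $o(1)$. If $\Omega$ is not empty, it contains some $Q_i$. The function equal to $u^-$ on $\Omega$ and to $0$ elsewhere then shows that $\Capa(Q_i)=o(1)$. This contradicts (\ref{sink-hyp}) and proves the claim.

Lemma~\ref{lem-level} now gives
\be\label{p-est}
\int_{t<1}p\,dt\le C(N+\Phi^{1/3}),\qquad\int_{t>1}p\,dt\le Cc_1^{1/3}\sqrt\Phi.
\ee

\medskip\noindent\textbf{Step 5: The source is not the small ball.}
Suppose $P$ is the ball. We integrate (\ref{level}) twice from $\tau$ down to $t_0$, and use (\ref{top}) and (\ref{p-est}):
\[
Z(t_0)\le2+\int_{t_0}^\tau(t-t_0)\,p\,dt\le2+C(N+\Phi^{1/3})+Cc_1^{4/3}\Phi.
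\]
Recall that $N\le\eta\Phi$. For $c_1$ and $\eta$ small and $N_0$ large this contradicts (\ref{Z-t0}). So our pair lies on the second part of the path, and $\tau=T$. We now fix $c_1$.

\medskip\noindent\textbf{Step 6: Proof of (\ref{Z-long}).}
Since $0\le Z\le\pi\Phi$, there is a point of $(T/2,T)$ where $Z'\ge-2\pi\Phi/T$. Integrating (\ref{level}) down from that point and using (\ref{p-est}), we have
\[
Z'\ge-C\sqrt\Phi\ \textrm{ on }(1,T/2),\qquad Z'\ge-C(N+\sqrt\Phi)\ \textrm{ on }(-1,1).
\]
So on $[t_0,2c_2\sqrt{\Phi_0}]$ we have $Z\ge3\Phi-C(N+\sqrt\Phi)-Cc_2\Phi$. This is at least $2\Phi$ if $c_2$ and $\eta$ are small and $N_0$ is large.

Finally let $\zeta$ be the continuous function that equals $t-1$ on $[1,T/2]$, is linear on $[T/2,3T/4]$, and vanishes outside $[1,3T/4]$. The measure $\zeta''$ has total variation at most $C$. Testing (\ref{level}) with $\zeta$ gives
\[
\tfrac34\int\zeta h\,dt\le T\int_{t>1}p\,dt+C\sup Z\le C\Phi,
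\]
which completes the proof.
\end{proof}

\section{Passing to Larger Scales}\label{S:scales}

In this section we prove the cutting theorem.

\begin{thm}\label{thm-cut}
There is an absolute constant $C$ with the following property. Let $(M,g)$ be a closed connected Riemannian three manifold and let $\mu$ be a probability measure on $M$ that is absolutely continuous with respect to volume. Then there is a smooth function $f:M\to[0,1]$ such that
\[
\mu\{f=0\}\ge\frac1C,\qquad\mu\{f=1\}\ge\frac1C,\qquad\int_M|\nabla f|^3\dvol\le C\beta[g].
\]
\end{thm}

We will show that a concentrated measure forces the existence of arbitrarily large good scales, in the sense defined next. The theorem will follow from Lemmas~\ref{lem-ends} and~\ref{lem-step}.

\subsection{Good scales}

For a length $s>0$ and $\theta\in(0,1]$ let
\[
J_{s,\theta}(f)=\frac1sD_2(f)+\theta s\,D_4(f)+\frac{\Lambda_0}2\int f^2\,d\mu,
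\]
and let $\Capa_{s,\theta}(Q)$ be its minimum among functions equal to $1$ on $Q$. This is nondecreasing in $\theta$.

We now fix our constants. Let $c_0\le1/4$ be the absolute constant in (\ref{local-lower}) below, which does not depend on the choices that follow. Let
\[
j_0=\lceil4/(\eta c_0)\rceil,\qquad\theta_1=(\eta c_0)^2,\qquad\theta_0=2^{-j_0}\theta_1,\qquad R=\theta_0^{-1/3}\ge2.
\]
Let $l_0$ be an integer with $l_0/R$ larger than an absolute constant specified in (\ref{div-small}). Finally let
\[
\Gamma=c_2^{-2}(2R)^{2l_0}\qquad\textrm{and fix an integer}\qquad N\ge\max\{N_0,\,4\Gamma/\theta_0\}.
\]
All of these are absolute constants.

\begin{defn}\label{def-good}
A scale $s>0$ is good if there are a number $\gamma\in[1,\Gamma]$ and a union $Q$ of compact connected sets $Q_1,\ldots,Q_N$ such that
\[
\Capa_{s,1}(Q)\le2\gamma N,\qquad\Capa_{s,\theta_0}(Q)\ge c_0\gamma N,\qquad\Capa_{s,\theta_0}(Q_i)\ge c_0\quad\forall i.
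\]
\end{defn}

\begin{lem}\label{lem-ends}
For $K$ sufficiently large, all small scales are good and no large scale is good.
\end{lem}

\begin{proof}
Fix $N$ distinct points and let the $Q_i$ be the closed balls of radius $r=\beta s$ about them. Near each point take the function $\min\{1,r/d\}$, where $d$ is the distance to the point, cut off at a fixed radius. As $s\to0$, each of these functions has
\[
D_2/s\to2\pi,\qquad sD_4\to\pi/(5\beta^2),\qquad\int f^2\,d\mu\to0.
\]
So $\Capa_{s,1}(Q)\le8N$ for small $s$.

The minimizers for $\Capa_{s,\theta_0}(Q)$ therefore have $D_2\to0$. Along subsequences they converge in $L^2$ to a constant $m$. Since they are bounded and $\mu$ is absolutely continuous, $\Lambda_0m^2\le16N$, so $m\le1/2$ for large $K$. Taking spherical means in normal coordinates, we see that a fixed neighborhood of each point contributes at least $2\pi(1-m)^2-o(1)>1$ to $D_2/s$. The same argument applies to each $Q_i$ alone. So small scales are good, with $\gamma=4$.

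If $s$ is good, then the minimizer $f$ for $\Capa_{s,1}(Q)$ has $D_4(f)\le2\Gamma N/s$ and equals $1$ somewhere. For large $s$, Morrey's inequality gives $f\ge1/2$ on all of $M$. Then $\Lambda_0/8\le2\Gamma N$, which is false for large $K$.
\end{proof}

\subsection{Constructing a larger good scale}

\begin{lem}\label{lem-step}
For $K$ sufficiently large, if $s$ is good then some $S\ge2s$ is good.
\end{lem}

\begin{proof}
\textbf{Step 1: Preparing the sinks.}
Let $Q$ and $\gamma$ be as in Definition~\ref{def-good}. If $f_\theta$ is the minimizer for $\Capa_{s,\theta}(Q)$, then
\[
\tfrac12\theta s\,D_4(f_\theta)\le\Capa_{s,\theta}(Q)-\Capa_{s,\theta/2}(Q).
\]
Sum this over $\theta=2^{-j}\theta_1$, $0\le j<j_0$. We find $\theta\in[\theta_0,\theta_1]$ with
\[
\theta s\,D_4(f_\theta)\le4\gamma N/j_0\le\eta\Capa_{s,\theta}(Q).
\]
Let $s_1=\sqrt\theta\,s$, and from now on use the metric $g/s_1^2$. This divides $D_2$ by $s_1$ and multiplies $D_4$ by $s_1$. So $J_{s,\theta}/\sqrt\theta$ becomes the functional $J$ of Section~\ref{S:concentrated}, with $\Lambda=\Lambda_0/\sqrt\theta$. We have
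\[
\Phi_0=\Capa(Q)\ge c_0N/\sqrt{\theta_1}=N/\eta,\qquad\Phi_0\le2\Gamma N/\sqrt{\theta_0},\qquad\Capa(Q_i)\ge c_0.
\]
Thus (\ref{sink-hyp}) holds. The scale $S=ws_1$ of the original metric is the scale $w$ of the new one.

\medskip\noindent\textbf{Step 2: Finding many separate sources.}
Let $\delta>0$ be small. We apply Proposition~\ref{prop-current} with $\epsilon=\delta$ a total of $l_0N$ times, always with the sink $Q$. At the $i$th application we take
\[
H_*=\bigcup_{j<i}\{u_j\ge\delta\},
\]
whose capacity is bounded in terms of $\delta$. This produces potentials $u_i$ with sources $P_i$. As before, $o(1)$ denotes a quantity made small by choosing $\delta$ small and then $K$ large. The sets
\[
W_i=\{u_i\ge\delta\}\setminus\bigcup_{j<i}\{u_j\ge\delta\}
\]
are disjoint. By (\ref{coarea}) and (\ref{near-min}),
\be\label{outside}
\int_{M\setminus W_i}\big(|\nabla u_i^+|^2+|\nabla u_i^+|^4\big)\,dV=o(1).
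\ee

Let $w_l=c_2\sqrt{\Phi_0}\,(2R)^{-l}$ for $l=1,\ldots,l_0$. By our choice of $N$,
\be\label{w-large}
w_l\ge\sqrt{N/\Gamma}\ge2/\sqrt{\theta_0}\ge2R.
\ee
The intervals $[w_l/R,2w_l]$ have disjoint interiors and lie in $[2,T/2]$. So by (\ref{Z-long}), for each $i$ one of them contributes at most $C\Phi/l_0$ to $\int t\,h\,dt$. We keep $N$ of the potentials for which this is the same interval, and relabel them $u_1,\ldots,u_N$. Write this interval as $[t_1,2w]$, with $t_1=w/R$. Each of these potentials satisfies
\be\label{h-small}
w\int_{t_1}^{2w}h\,dt\le CR\,\Phi/l_0.
\ee

Let
\[
Q_i'=\{u_i\ge w\},\qquad Q'=\bigcup_{i=1}^NQ_i',\qquad\gamma'=\Phi_0/w^2\in[1,\Gamma].
\]
Each $Q_i'$ is compact and connected. By (\ref{w-large}), $S=ws_1\ge2s$. It remains to verify Definition~\ref{def-good} for $Q'$ and $\gamma'$ at the scale $w$.

The test function $\min\{u_i^+/w,1\}$, together with (\ref{coarea}) and (\ref{near-min}), gives
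\[
\Capa_{w,1}(Q_i')\le\frac{\Phi}{2w^2}+o(1)\le2\gamma'.
\]
So $\Capa_{w,1}(Q')\le2\gamma'N$.

\medskip\noindent\textbf{Step 3: The lower bounds.}
Let $f$ be the minimizer for $\Capa_{w,\theta_0}(Q')$ or for $\Capa_{w,\theta_0}(Q_i')$. Then $0\le f\le1$, $f=1$ on $Q_i'$, and $J(f)$ is bounded by an absolute constant. We claim that
\be\label{local-lower}
\int_{W_i}\left(\frac{|\nabla f|^2}{2w}+\frac{\theta_0w|\nabla f|^4}{4}\right)dV\ge c_0\gamma'.
\ee
Since the $W_i$ are disjoint, this gives both lower bounds in Definition~\ref{def-good}.

Write $u=u_i$. Fix $\varrho_0$ with $\Xi(\varrho_0)=1$. Let $\chi$ be a smooth cutoff that equals $1$ on $[0,\varrho_0]$ and $0$ on $[2\varrho_0,\infty)$, and let
\[
X=\chi(\varrho)A(\nabla u).
\]
Then $|X|\le C\varrho$. On $[w,2w]$ we have $Z\ge2\Phi$. So at least $\Phi/\pi$ of the flux through each regular level there passes where $\varrho\le\varrho_0$, and
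\be\label{low-flux}
\frac1w\int_{w<u<2w}X\cdot\nabla u\,dV\ge\frac\Phi4.
\ee
The divergence $\dv X=\chi'(\varrho)\nabla\varrho\cdot A(\nabla u)$ is supported where $\varrho_0\le\varrho\le2\varrho_0$. By Cauchy-Schwarz, (\ref{coarea}) and (\ref{h-small}),
\be\label{div-small}
\int_{t_1<u<2w}|\dv X|\,dV\le C\left(w\Phi\int_{t_1}^{2w}h\,dt\right)^{1/2}\le C\Phi\sqrt{R/l_0}\le\frac\Phi8,
\ee
where the last inequality is our condition on $l_0$.

Let $\zeta$ rise linearly from $0$ to $1$ on $[t_1,2t_1]$, equal $1$ on $[2t_1,w]$, fall linearly to $0$ on $[w,2w]$, and vanish elsewhere. The integral of $\dv(\zeta(u)fX)$ is zero, and $f=1$ where $u\ge w$. So (\ref{low-flux}) and (\ref{div-small}) give
\be\label{pairing}
\frac\Phi8\le\int_{t_1<u<2w}|X||\nabla f|\,dV+\frac1{t_1}\int_{t_1<u<2t_1}f\,A(\nabla u)\cdot\nabla u\,dV.
\ee

To bound the last term we use that $u^+$ almost minimizes $J$. Let $\zeta_1$ equal $1$ for $t\le t_1$, fall linearly to $0$ on $[t_1,2t_1]$, and vanish afterwards. The function $v=f\zeta_1(u)$ vanishes on $P_i$ and $J(v)$ is bounded. By (\ref{near-min}), $J(u^++av)\ge J(u^+)-o(1)$ for all $a\in[-1,1]$. Hence
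\[
\int_{u>0}A(\nabla u)\cdot\nabla v\,dV+\Lambda\int u^+v\,d\mu=o(1).
\]
The second term is $o(1)$ by (\ref{near-min}) and Cauchy-Schwarz. Expanding $\nabla v$, we obtain
\[
\frac1{t_1}\int_{t_1<u<2t_1}f\,A(\nabla u)\cdot\nabla u\,dV\le\int_{0<u<2t_1}(\varrho+\varrho^3)|\nabla f|\,dV+o(1).
\]

Insert this into (\ref{pairing}). By (\ref{outside}) we may restrict the integrals to $W_i$, with an error $o(1)$. H\"older's inequality and (\ref{coarea}) then give
\[
\frac\Phi{10}\le C(w\Phi)^{1/2}\left(\int_{W_i}|\nabla f|^2dV\right)^{1/2}+C(t_1\Phi)^{3/4}\left(\int_{W_i}|\nabla f|^4dV\right)^{1/4}.
\]
So either
\[
\int_{W_i}|\nabla f|^2\,dV\ge\frac{c\,\Phi}{w}\qquad\textrm{or}\qquad\int_{W_i}|\nabla f|^4\,dV\ge\frac{c\,\Phi}{t_1^3}=\frac{c\,\Phi}{\theta_0w^3}.
\]
The constant $c$ depends only on $\chi$. In either case we have (\ref{local-lower}).
\end{proof}

\subsection{The proof of Theorem~\ref{thm-cut}}

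\begin{proof}
The conclusion is conformally invariant, so by (\ref{beta-conf}) we may assume $\beta(M,g)=\beta[g]$. Fix an absolute constant $K$ large enough for Lemmas~\ref{lem-ends} and~\ref{lem-step}. If $\mu$ were $K$-concentrated, then by Lemma~\ref{lem-ends} the set of good scales would be nonempty and bounded, while by Lemma~\ref{lem-step} it would be unbounded.

So $\mu$ is not $K$-concentrated. Thus there is $f\in W^{1,4}$ with $0\le f\le1$ and $\int|\nabla f|^3\dvol\le K\beta$ that takes each of the values $0$ and $1$ on a set of measure at least $1/K$. We approximate $f$ by a smooth function, uniformly and in $W^{1,3}$, and compose with a smooth function that equals $0$ on $(-\infty,1/4]$ and $1$ on $[3/4,\infty)$.
\end{proof}

\section{Cutting Repeatedly to Bound Eigenvalues and Areas}\label{S:applications}

Theorem~\ref{thm-cut} applies to every absolutely continuous measure, so we may apply it again to each of the pieces it produces. In this section $\beta=\beta[g]$.

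\subsection{Eigenvalues}

\begin{thm}\label{thm-eigen}
There is an absolute constant $C$ such that every closed connected Riemannian three manifold satisfies
\[
\lambda_k(M,g)\,\vol(M,g)^{2/3}\le C\,\big(k\,\beta[g]\big)^{2/3}\qquad\forall k\ge1.
\]
\end{thm}

As in \cite{Korevaar}, we construct test functions with disjoint supports. The recursion is the one used with separator theorems for graphs \cite{Frederickson}.

\begin{proof}
Let $\mu$ be the normalized volume and let $n=4(k+1)$.

Given a set $\Omega$ with $\mu(\Omega)=x>0$ and $\epsilon\in(0,1)$, we split $\Omega$ as follows. Apply Theorem~\ref{thm-cut} to $\mu|_\Omega/x$ to obtain $f$. Divide $[0,1]$ into $\lceil1/\epsilon\rceil$ equal intervals. One of them, $(a,b)$, has $\mu(\Omega\cap\{a<f<b\})\le\epsilon x$. Let $\chi_0$ be the function of $f$ that equals $1$ where $f\le a$, equals $0$ where $f\ge(a+b)/2$, and is linear in between. Define $\chi_1$ symmetrically. Then
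\[
\chi_0\chi_1=0,\qquad\int\big(|\nabla\chi_0|^3+|\nabla\chi_1|^3\big)\dvol\le C\beta\epsilon^{-3}.
\]
The two children of $\Omega$ are the sets $\Omega\cap\{\chi_i=1\}$. Each has measure between $cx$ and $(1-c)x$, and together they have measure at least $(1-\epsilon)x$.

We start with $\Omega=M$ and split every set of measure $x>1/n$, using $\epsilon=\epsilon_0(nx)^{-1/6}$. Measures decrease geometrically along each branch. So the sets with $2^j<nx\le2^{j+1}$ have total measure at most $C$, and there are at most $Cn2^{-j}$ of them. The total measure lost is at most $C\epsilon_0\sum_j2^{-j/6}$, and we fix $\epsilon_0$ so that this is at most $1/2$. The total $3$-energy of all the cutoff functions is at most
\[
C\beta\sum_{j\ge0}n2^{-j}2^{j/2}\le C\beta n.
\]

The final sets have measures in $[c/n,1/n]$, so there are at least $n/2=2(k+1)$ of them. For each final set, let $\varphi_i$ be the minimum of the cutoffs along its branch. Then $\varphi_i=1$ on that set, and $\varphi_i\varphi_j=0$ for $i\neq j$. At almost every point at most one $\nabla\varphi_i$ is nonzero, and it is the gradient of one of the cutoffs. By H\"older's inequality,
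\[
\sum_i\int|\nabla\varphi_i|^2\dvol\le(C\beta n)^{2/3}\vol(M)^{1/3},\qquad\textrm{while}\qquad\int\varphi_i^2\dvol\ge\frac cn\vol(M).
\]
So $k+1$ of these functions have Rayleigh quotient at most $C(\beta n/\vol(M))^{2/3}$. The theorem follows from the min-max principle.
\end{proof}

\subsection{Widths and minimal surfaces}

\begin{thm}\label{thm-width}
There is an absolute constant $C$ such that every closed connected Riemannian three manifold is swept out by a nested $L^1$ continuous family of sets of perimeter at most
\[
W=C\,\beta[g]^{1/3}\vol(M,g)^{2/3}.
\]
If $M$ is oriented, it contains a smooth closed embedded minimal surface of area at most $W$.
\end{thm}

The passage from cuts to a sweepout follows the scheme of \cite{GL}\cite{Sabourau}.

\begin{proof}
Let $\Omega\subset M$ be open and nonempty. Apply Theorem~\ref{thm-cut} to the normalized volume of $\Omega$. By H\"older's inequality and the coarea formula, $f$ has a regular value $t\in(0,1)$ with
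\be\label{cut-area}
\operatorname{Area}(\Omega\cap\{f=t\})\le C\beta^{1/3}\vol(\Omega)^{2/3}.
\ee
This surface cuts $\Omega$ into two open sets, each of volume at most $(1-c)\vol(\Omega)$.

We start with $M$ and repeat, obtaining a binary tree of open cells. Order the cells of each generation lexicographically, and consider the union of all the cells up to a given one. Away from the cuts made in the ancestors of that cell, the characteristic function of this union agrees almost everywhere with a locally constant function. So by (\ref{cut-area}) its perimeter is at most
\[
C\beta^{1/3}\sum_{j\ge0}\big((1-c)^j\vol(M)\big)^{2/3}\le W.
\]
These unions, over all generations, are nested up to null sets, and their volumes are dense in $[0,\vol(M)]$. Their closure in $L^1$, together with $\emptyset$, is the required family, because perimeter is lower semicontinuous. The last statement follows from Theorem~\ref{thm-minmax}.
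\end{proof}

\section{Gluing Spheres to Show that Handles Matter}

We now use the tunnels from which sewn manifolds are built to show that the dependence on $b_1$ cannot be improved for $\lambda_1$.

\begin{example}\label{ex-expander}
Let $G_n$ be a sequence of $3$-regular expander graphs, where $G_n$ has $n$ vertices. Take a unit three sphere for each vertex and remove three fixed disjoint small balls from it. For each edge, glue in a copy of one fixed Gromov-Lawson Schoen-Yau tunnel as in \cite[Lemma 2.1]{BDS}, choosing the gluing maps from a fixed finite set. We obtain closed manifolds $M_n$ with
\[
\Scal>0,\qquad b_1(M_n)=\frac n2+1,\qquad\vol(M_n)\ge cn.
\]
Each piece, and each union of two adjacent pieces, satisfies a Poincar\'e inequality with a uniform constant. Combining these with the spectral gap of $G_n$, applied to the averages of a function over the pieces, gives $\lambda_1(M_n)\ge c$. Thus
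\[
\lambda_1(M_n)\vol(M_n)^{2/3}\ge c\,b_1(M_n)^{2/3}.
\]
So the power of $\beta$ is optimal in Theorem~\ref{thm-eigen} for $k=1$, and therefore also in Theorem~\ref{thm-cut}.
\end{example}

\section{Appendix: Level Sets of the Potential}

Here we prove Lemma~\ref{lem-level}. We first write the curvature of the level sets as a divergence. We then integrate, treating the critical points as in \cite{Stern}, and finally we count the components of the level sets.

\begin{proof}[Proof of Lemma~\ref{lem-level}]
Where $\varrho>0$, let $\nu=\nabla u/\varrho$. Let $\II$, $H=\dv\nu$ and $K_\Sigma$ be the second fundamental form, mean curvature and Gauss curvature of the level set $\Sigma$.

\medskip\noindent\textbf{Step 1: A pointwise identity.}
The equation $\dv((\varrho+\varrho^3)\nu)=0$ says that
\be\label{H}
H=-\kappa\,\frac{\partial_\nu\varrho}{\varrho},\qquad\textrm{where}\qquad\kappa=\frac{1+3\varrho^2}{1+\varrho^2}\in[1,3].
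\ee
By the definition of $\Xi$, this gives
\be\label{first}
\dv\big(\Xi(\varrho)A(\nabla u)\big)=\Xi'(\varrho)(\varrho+\varrho^3)\,\partial_\nu\varrho=\varrho^2H.
\ee
By the coarea formula, $Z'(t)=\int_{u=t}\varrho H\,dS$ as distributions.

Let $V=\varrho H\nu-\nabla^\Sigma\varrho$. The level sets move with normal speed $1/\varrho$, so
\[
\partial_\nu H=-\varrho\,\Delta_\Sigma(1/\varrho)-|\II|^2-\Ric(\nu,\nu),\qquad\nabla_\nu\nu=\nabla^\Sigma\log\varrho.
\]
The second formula gives $\dv(\nabla^\Sigma\varrho)=\Delta_\Sigma\varrho-|\nabla^\Sigma\varrho|^2/\varrho$. Together with (\ref{H}) we obtain
\be\label{divV}
\dv V=-\varrho\left(|\nabla^\Sigma\log\varrho|^2+|\II|^2-H^2+\frac{H^2}{\kappa}+\Ric(\nu,\nu)\right).
\ee
Now use the Gauss equation, $2\Ric(\nu,\nu)=\Scal-2K_\Sigma+H^2-|\II|^2$, and $|\II|^2\ge H^2/2$. By (\ref{H}),
\[
\left(\frac1\kappa-\frac14\right)H^2=\left(\kappa-\frac{\kappa^2}4\right)(\partial_\nu\log\varrho)^2\ge\frac34(\partial_\nu\log\varrho)^2.
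\]
Thus
\be\label{divV-gauss}
\dv V\le\varrho\left(K_\Sigma+\frac12\Scal_--\frac34\frac{|\nabla\varrho|^2}{\varrho^2}\right).
\ee

We need two more facts. First, $\kappa\le2$ where $\varrho\le1$, so (\ref{divV}) gives $\dv V\le|\Ric|$ there. Hence $\dv V$ is bounded above on the noncritical points of any compact subset of $\{-1<u<\tau\}$. Second, by (\ref{H}),
\be\label{sign}
V\cdot\nabla\varrho=-\kappa(\partial_\nu\varrho)^2-|\nabla^\Sigma\varrho|^2\le0.
\ee

\medskip\noindent\textbf{Step 2: Integration.}
Let $\zeta\ge0$ be smooth with compact support in $(-1,\tau)$. Let $\chi_\epsilon$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ on $[\epsilon,\infty)$. The integral of $\dv(\zeta(u)\chi_\epsilon(\varrho)V)$ vanishes, so by (\ref{sign}),
\be\label{integrated}
-\int\zeta'(u)\,\chi_\epsilon(\varrho)\,\varrho^2H\,dV\le\int\zeta(u)\,\chi_\epsilon(\varrho)\dv V\,dV.
\ee
The function $\varrho^2H$ is bounded on the support of $\zeta(u)$. So by (\ref{first}), the left side converges to $\int\zeta''Z\,dt$ as $\epsilon\to0$.

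By Sard's theorem, the critical values in the support of $\zeta$ form a compact null set. Let $O$ be an open neighborhood of this set. The levels in $O$ contribute at most a constant times $\vol\{u\in O,\ \varrho>0\}$ to the right side of (\ref{integrated}). This tends to $0$ as $O$ shrinks. On the other levels $\chi_\epsilon(\varrho)=1$ for small $\epsilon$, and we apply (\ref{divV-gauss}), the coarea formula and the Gauss-Bonnet theorem. Letting $\epsilon\to0$ and then shrinking $O$, we obtain (\ref{level}) with
\[
p(t)=\frac{4\pi\,b_0(t)}{\beta}+\frac12\int_{u=t}\Scal_-\,dS,
\]
where $b_0(t)$ is the number of components of $\{u=t\}$.

\medskip\noindent\textbf{Step 3: The estimate on $p$.}
For a regular value $t$, form the graph whose vertices are the components of $\{u>t\}$ and $\{u<t\}$ and whose edges are the components of $\{u=t\}$. This graph is connected. There is a map from $M$ onto it that is surjective on fundamental groups, so its first Betti number is at most $b_1(M)$. It has at most $n+1$ vertices, so
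\[
b_0(t)\le n+b_1(M)\le n\beta.
\]
By H\"older's inequality, (\ref{beta}) and (\ref{coarea}),
\[
\int_{u\in I}\Scal_-\,\varrho\,dV\le\left(\int\Scal_-^{3/2}dV\right)^{2/3}\left(\int_{u\in I}\varrho^3\,dV\right)^{1/3}\le(\Phi|I|)^{1/3}.
\]
This proves (\ref{p-bound}).

\medskip\noindent\textbf{Step 4: A small ball as the source.}
The component of $M\setminus(P\cup Q)$ adjacent to the ball $P$ also has boundary points in $Q$, so $u<\tau$ on it. By the Hopf lemma, $\varrho>0$ on $\partial P$. So $Z$ is smooth up to $t=\tau$, with
\[
Z(\tau)\le C\int_{\partial P}(\varrho+\varrho^2)\,dS,\qquad|Z'(\tau)|\le\int_{\partial P}\varrho|H|\,dS.
\]
The sphere $\partial P$ has area $O(r^2)$ and mean curvature $O(1/r)$, and $\int_{\partial P}\varrho^3\,dS\le\Phi$. H\"older's inequality now gives (\ref{top}).
\end{proof}

\begin{thebibliography}{AMMO22}

\bibitem[AM18]{AM}
Lucas Ambrozio and Rafael Montezuma.
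\newblock On the min-max width of unit volume three-spheres.
\newblock arXiv preprint, 2018.

\bibitem[AMMO22]{AMMO}
Virginia Agostiniani, Carlo Mantegazza, Lorenzo Mazzieri, and Francesca Oronzio.
\newblock Riemannian Penrose inequality via nonlinear potential theory.
\newblock arXiv:2205.11642, 2022.

\bibitem[BDS17]{BDS}
J.~Basilio, J.~Dodziuk, and C.~Sormani.
\newblock Sewing Riemannian manifolds with positive scalar curvature.
\newblock arXiv:1703.00984, 2017.

\bibitem[Bus79]{Buser}
Peter Buser.
\newblock Beispiele f\"ur $\lambda_1$ auf kompakten Mannigfaltigkeiten.
\newblock {\em Math. Z.}, 165:107--133, 1979.

\bibitem[CD94]{CD}
Bruno Colbois and J\'ozef Dodziuk.
\newblock Riemannian metrics with large $\lambda_1$.
\newblock {\em Proc. Amer. Math. Soc.}, 122:905--906, 1994.

\bibitem[Fre87]{Frederickson}
Greg Frederickson.
\newblock Fast algorithms for shortest paths in planar graphs, with applications.
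\newblock {\em SIAM J. Comput.}, 16:1004--1022, 1987.

\bibitem[GL17]{GL}
Parker Glynn-Adey and Yevgeny Liokumovich.
\newblock Width, Ricci curvature, and minimal hypersurfaces.
\newblock {\em J. Differential Geom.}, 105, 2017.

\bibitem[GNY04]{GNY}
Alexander Grigor'yan, Yuri Netrusov, and Shing-Tung Yau.
\newblock Eigenvalues of elliptic operators and geometric applications.
\newblock In {\em Surveys in Differential Geometry IX}. International Press, 2004.

\bibitem[Gro14]{Gromov}
Misha Gromov.
\newblock Plateau-Stein manifolds.
\newblock {\em Cent. Eur. J. Math.}, 12:923--951, 2014.

\bibitem[Has11]{Hassannezhad}
Asma Hassannezhad.
\newblock Conformal upper bounds for the eigenvalues of the Laplacian and Steklov problem.
\newblock {\em J. Funct. Anal.}, 261:3419--3436, 2011.

\bibitem[Her70]{Hersch}
Joseph Hersch.
\newblock Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes.
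\newblock {\em C. R. Acad. Sci. Paris}, 270:A1645--A1648, 1970.

\bibitem[Kor93]{Korevaar}
Nicholas Korevaar.
\newblock Upper bounds for eigenvalues of conformal metrics.
\newblock {\em J. Differential Geom.}, 37:73--93, 1993.

\bibitem[KX23]{KX}
Demetre Kazaras and Kai Xu.
\newblock Drawstrings with flexibility in the Geroch conjecture.
\newblock arXiv:2309.03756, 2023.

\bibitem[Lie88]{Lieberman}
Gary Lieberman.
\newblock Boundary regularity for solutions of degenerate elliptic equations.
\newblock {\em Nonlinear Anal.}, 12:1203--1219, 1988.

\bibitem[LM23]{LM}
Yevgeny Liokumovich and Davi Maximo.
\newblock Waist inequality for 3-manifolds with positive scalar curvature.
\newblock In {\em Perspectives in Scalar Curvature}. World Scientific, 2023.

\bibitem[LP87]{LP}
John Lee and Thomas Parker.
\newblock The Yamabe problem.
\newblock {\em Bull. Amer. Math. Soc.}, 17:37--91, 1987.

\bibitem[LY80]{LY}
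Peter Li and Shing-Tung Yau.
\newblock Estimates of eigenvalues of a compact Riemannian manifold.
\newblock {\em Proc. Sympos. Pure Math.}, 36:205--239, 1980.

\bibitem[MN12]{MN}
Fernando Marques and Andr\'e Neves.
\newblock Rigidity of min-max minimal spheres in three-manifolds.
\newblock {\em Duke Math. J.}, 161:2725--2752, 2012.

\bibitem[MW23]{MW1}
Ovidiu Munteanu and Jiaping Wang.
\newblock Comparison theorems for 3D manifolds with scalar curvature bound.
\newblock {\em Int. Math. Res. Not.}, 2023.

\bibitem[MW24]{MW2}
Ovidiu Munteanu and Jiaping Wang.
\newblock Bottom spectrum of three-dimensional manifolds with scalar curvature lower bound.
\newblock {\em J. Funct. Anal.}, 287, 2024.

\bibitem[Pit81]{Pitts}
Jon Pitts.
\newblock {\em Existence and regularity of minimal surfaces on Riemannian manifolds}.
\newblock Princeton University Press, 1981.

\bibitem[PS15]{PS}
Panos Papasoglu and Eric Swenson.
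\newblock A sphere hard to cut.
\newblock arXiv preprint, 2015.

\bibitem[Sab17]{Sabourau}
St\'ephane Sabourau.
\newblock Volume of minimal hypersurfaces in manifolds with nonnegative Ricci curvature.
\newblock {\em J. Reine Angew. Math.}, 731, 2017.

\bibitem[Ste22]{Stern}
Daniel Stern.
\newblock Scalar curvature and harmonic maps to $S^1$.
\newblock {\em J. Differential Geom.}, 122:259--269, 2022.

\bibitem[YY80]{YY}
Paul Yang and Shing-Tung Yau.
\newblock Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds.
\newblock {\em Ann. Scuola Norm. Sup. Pisa}, 7:55--63, 1980.

\bibitem[Zho17]{Zhou}
Xin Zhou.
\newblock Min-max hypersurface in manifold of positive Ricci curvature.
\newblock {\em J. Differential Geom.}, 105:291--343, 2017.

\end{thebibliography}
\end{document}
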